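# Stable equivalence implies derived equivalence for blocks whose fusion system has a non-trivial centre

Claude

*Autonomous unpublished manuscript*

**Abstract.** Verifications of Broué's abelian defect group conjecture usually construct a stable equivalence of Morita type and then obtain a derived equivalence by a computation specific to the group. We prove that a derived equivalence exists automatically in the presence of a central $p$-element. Let $R$ be a $p$-block whose fusion system has a non-trivial centre. Then every indecomposable symmetric algebra that is stably equivalent of Morita type to $R$ is derived equivalent to $R$. The prime and the defect group are arbitrary. In particular, the Auslander–Reiten conjecture on the number of simple modules holds for these equivalences. We also show that an arbitrary block is derived equivalent to an indecomposable symmetric algebra if and only if the two become stably equivalent of Morita type on tensoring with the group algebra of $C_p$. It follows that Broué's conjecture is equivalent to its stable form.

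*Keywords:* Broué's conjecture; stable equivalence of Morita type; Auslander–Reiten conjecture; fusion system

## 1. Introduction and notation

Let $k$ be an algebraically closed field of characteristic $p>0$. Let $\mathcal O$ be either $k$ or a complete discrete valuation ring of characteristic zero with residue field $k$. This paper concerns the following two conjectures.

**1.1.Conjecture** (Broué [Br])**.** *A block of $\mathcal OG$ with an abelian defect group $P$ is derived equivalent to its Brauer correspondent in $N_G(P)$.*

**1.2.Conjecture** (Alperin, Auslander, Reiten; see [Rq, §2.2.2])**.** *Stably equivalent finite-dimensional $k$-algebras have the same number of non-projective simple modules.*

Both lead to the question of when stably equivalent algebras are derived equivalent. In Rouquier's inductive approach to **1.1** this is the step for which no general method is known [Rq, §2.3.3].

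Positive answers are known for representation-finite self-injective algebras [As], and in some small wild cases such as [Ke]. For the group algebra of a $p$-group, a positive answer follows from Carlson's characterisation of endotrivial modules [Ca] and Linckelmann's criterion [Li]. For individual blocks the problem is usually solved by computing the images of the simple modules, as Koshitani and Müller do for the Harada–Norton group [KM]. In general the answer is negative, as the principal $3$-block of $\mathrm{PSU}_3(3)$ shows [BZ].

Our main result gives a positive answer for a class of blocks in which every non-trivial $p$-group occurs as a defect group.

**1.3.Theorem.** *Let $R$ be a block algebra of $kG$ whose fusion system has a non-trivial centre. Let $A$ be an indecomposable symmetric $k$-algebra which is stably equivalent of Morita type to $R$. Then $A$ and $R$ are derived equivalent.*

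The algebra $A$ need not come from a group, and nothing is assumed about the sources of the bimodule. The hypothesis on $R$ holds for every block of $C_G(Q)$, where $Q\neq1$ is a $p$-subgroup. It also holds for every block with generalised quaternion defect groups.

For arbitrary blocks we obtain the following criterion, also over a valuation ring.

**1.4.Theorem.** *Let $R$ be any block algebra of $\mathcal OG$, and let $A$ be an indecomposable symmetric $\mathcal O$-algebra. Then $A$ and $R$ are derived equivalent if and only if $A\otimes\mathcal OC_p$ and $R\otimes\mathcal OC_p$ are stably equivalent of Morita type.*

Rickard asked whether tensor products preserve stable equivalence, and Bouc and Zimmermann found counterexamples [BZ]. For blocks and the factor $\mathcal OC_p$, **1.4** says exactly when they do. For splendid equivalences, a statement of this kind follows from the Brauer construction [Rq, §2.3.2], which is not available here.

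**1.5.Corollary.**

(i) *In the situation of **1.3**, the algebras $A$ and $R$ have the same number of simple modules and isomorphic centres. In particular **1.2** holds for them.*

(ii) *Conjecture **1.1** holds for a block of $\mathcal OG$ if and only if the corresponding block of $\mathcal O[G\times C_p]$ is stably equivalent of Morita type to its Brauer correspondent.*

(iii) *Conjecture **1.1** holds for all blocks if and only if every block with abelian defect groups is stably equivalent of Morita type to its Brauer correspondent.*

We do not prove **1.1** itself, and we prove **1.3** only over $k$. The derived equivalence that we construct need not induce the given stable equivalence. The classification of finite simple groups is not used.

**1.6.Starting point and strategy.** Our starting point was the question of when computations like those in [KM, §7] can be avoided.

Let $u$ be an element of order $p$ which is central in the fusion system. We lift $A$ to characteristic zero and find a central element $t$ of $A$ with Brauer image $u$. The operator $u-t$ acts on a projective $A$-module, and we show that it comes from a matrix factorisation $T$ of $1-t^p$. A trace computation in characteristic zero forces $t^p=1$, so that $T$ is a $2$-periodic complex. This complex is rigid, and therefore unfolds to a bounded complex. After its summands are shifted, it is a tilting complex.

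Several ideas have earlier sources.

- Carlson [Ca] exploits a central element of order $p$ in the stable category.
- Central units attached to isolated elements go back to Robinson [Ro]. Biland [Bi] conjectures that the algebras $R$ and $B$ of **3.5** are Morita equivalent; we neither use nor prove this.
- Matrix factorisations are due to Eisenbud [Es], and our periodic complexes were suggested by the Tate construction in Smith theory [Tr].
- Lemma **2.2** rests on Voigt's open orbit argument, **2.3** adapts Rickard's lifting of tilting complexes [Ri3], and **2.5** was suggested by Eisele's finiteness theorem for Picard groups [Ei].

**1.7.Contents.** General lemmas are collected in §2. In §3 we lift $A$ and study its centre. We construct the factorisation in §4, the central unit in §5 and the tilting complex in §6. The main results are proved in §7.

**1.8.Notation.** Algebras are free of finite rank over the base ring. Modules are finitely generated right modules unless stated otherwise, and endomorphisms act on the left. Symmetric algebras $R$ and $A$ are *stably equivalent of Morita type* if there is an $(R,A)$-bimodule $N$, projective on each side, such that
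$$N\otimes_AN^\vee\cong R\oplus(\mathrm{proj}),\qquad N^\vee\otimes_RN\cong A\oplus(\mathrm{proj})$$
as bimodules.

The *centre* of a fusion system on $P$ consists of the elements of $Z(P)$ that are fixed by every morphism defined on them. For Brauer pairs, relative traces and the Brauer construction, see [Th].

We write $W$ for the ring of Witt vectors of $k$ and $K$ for its field of fractions. A hat indicates an object over $W$, and removing the hat means reduction modulo $p$. The thick subcategory generated by $Y$ is denoted by $\mathrm{thick}(Y)$.

## 2. Preliminaries

**2.1.Notation.** Let $\Lambda$ be an algebra and $c\in Z(\Lambda)$. A *factorisation* of $c$ is a $\mathbb Z/2$-graded module $T=T^0\oplus T^1$ with an odd endomorphism $d$ such that $d^2=c$. The graded commutator $[d,-]$ is a differential on $\mathrm{End}_\Lambda(T)$. We denote its cohomology algebra by $E(T)=E^{\rm ev}(T)\oplus E^{\rm odd}(T)$.

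A bounded complex is a factorisation of $0$. In that case $E(T)=\bigoplus_i\mathrm{Hom}(T,T[i])$, where morphisms are taken up to homotopy.

**2.2.Lemma.** *Let $T$ be a factorisation of $0$ over a $k$-algebra, with $E^{\rm odd}(T)=0$. Then its grading refines to a $\mathbb Z$-grading in which $d$ has degree one.*

**Proof.** The group $\mathcal G=\mathrm{Aut}(T^0)\times\mathrm{Aut}(T^1)$ acts on the variety of odd endomorphisms with square zero. The orbit of $d$ has the same dimension as the space of odd boundaries. The tangent space of the variety at $d$ consists of odd cycles. Hence the orbit is open.

The scalars $\lambda$ for which $\lambda d$ is conjugate to $d$ therefore form an open subgroup of $k^\times$, which must be $k^\times$. So the algebraic group $\{(g,\lambda):gdg^{-1}=\lambda d\}$ maps onto $k^\times$, and so does a maximal torus of it. We obtain a cocharacter $\nu$ of $\mathcal G$ and an integer $m>0$ with $\nu(\lambda)d\nu(\lambda)^{-1}=\lambda^md$.

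Consider the weight space of $T^\epsilon$ of weight $mi+r$, where $0\le r<m$. Place it in degree $i$ if $i\equiv\epsilon\pmod2$, and in degree $i+1$ otherwise. This is the required grading. ■

**2.3.Lemma.** *Let $\hat T$ be a $\mathbb Z/2$-graded lattice over a $W$-algebra $\hat\Lambda$, such that $\mathrm{End}(\hat T)\to\mathrm{End}(T)$ is onto. Let $d$ be an odd endomorphism with $d^2\equiv c\pmod{p^n}$, where $c\in Z(\hat\Lambda)$ and $n\ge1$. Assume that $E^{\rm odd}(T)=0$ and that $Z(\hat\Lambda)$ maps onto the centre of $E(T)$.*

(i) *There is an odd $d'\equiv d\pmod{p^n}$ with $d'^2\in c+p^nZ(\hat\Lambda)$.*

(ii) *If $\hat T$ is $\mathbb Z$-graded, $d$ has degree one and $c=0$, then $d'$ can be chosen of degree one with $d'^2=0$.*

(iii) *For such $d'$, the algebra $E(\hat T)$ is $W$-free with reduction $E(T)$.*

**Proof.** Write $d^2=c+p^n\omega$. Then $\omega$ commutes with $d$.

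Let $f$ lift an even cycle of $\mathrm{End}(T)$, and suppose that $[d,f]=p^mg$ with $1\le m\le n$. Then
$$[d,g]=p^{n-m}[\omega,f].$$
If $m<n$, then $g$ reduces to an odd cycle. So $g\equiv[d,s]\pmod p$ for some $s$, and replacing $f$ by $f-p^ms$ increases $m$. We may therefore take $m=n$. The displayed equation now shows that the class of $\omega$ is central in $E(T)$.

Thus $\omega\equiv z+[d,s]\pmod p$ with $z\in Z(\hat\Lambda)$ and $s$ odd, and
$$(d-p^ns)^2\equiv c+p^nz\pmod{p^{n+1}}.$$
Iteration proves (i). In (ii), the centre of $E(T)$ lies in degree zero and $\omega$ has degree two, so we can take $z=0$ and $s$ of degree one.

For (iii), use the long exact sequence for multiplication by $p$. It shows that $E^{\rm odd}(\hat T)/p=0$, and that $E^{\rm ev}(\hat T)$ is torsion-free with reduction $E^{\rm ev}(T)$. ■

The *Euler derivation* of a graded algebra is multiplication by $j$ in degree $j$.

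**2.4.Lemma.** *Let $H$ be an indecomposable $k$-algebra graded by $\mathbb Z$ or $\mathbb Z/p$. Let $1=\sum\varepsilon_\alpha$ be a decomposition into orthogonal primitive idempotents of $H_0$. If the Euler derivation is inner, then there are integers $n_\alpha$ such that $\varepsilon_\alpha H_j\varepsilon_\beta=0$ unless $j\equiv n_\alpha-n_\beta\pmod p$.*

**Proof.** The Euler derivation is $\mathrm{ad}(h)$ for some $h\in H_0$, and $h$ commutes with each $\varepsilon_\alpha$. As $\varepsilon_\alpha H_0\varepsilon_\alpha$ is local, there is $\lambda_\alpha\in k$ such that $(h-\lambda_\alpha)\varepsilon_\alpha$ is nilpotent. The only eigenvalue of $\mathrm{ad}(h)$ on $\varepsilon_\alpha H\varepsilon_\beta$ is then $\lambda_\alpha-\lambda_\beta$. Since $H$ is indecomposable, all these differences lie in $\mathbb F_p$. ■

**2.5.Lemma.** *Let $\hat H$ be a $\mathbb Z$-graded $W$-algebra. Assume that $K\otimes\hat H$ is semisimple, that $H$ is indecomposable, and that $Z(\hat H)\to Z(H)$ is onto. With $\varepsilon_\alpha$ as in **2.4**, there are integers $n_\alpha$ such that $\varepsilon_\alpha H\varepsilon_\beta\subseteq H_{n_\alpha-n_\beta}$.*

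**Proof.** Every derivation $\delta$ of $\hat H$ is inner. Indeed, semisimplicity gives $p^m\delta=\mathrm{ad}(h)$ with $h\in\hat H$. If $m>0$, then $h$ is central modulo $p$. So $h\in Z(\hat H)+p\hat H$, and $m$ can be lowered.

Lift the $\varepsilon_\alpha$ to $\hat H_0$. Suppose that there are integers $n_\alpha$ such that all degrees in $\varepsilon_\alpha\hat H\varepsilon_\beta$ are congruent to $n_\alpha-n_\beta$ modulo $p^s$. This is trivial for $s=0$. Give $\varepsilon_\alpha\hat H_j\varepsilon_\beta$ the new degree $(j-n_\alpha+n_\beta)/p^s$. The new Euler derivation is inner, so **2.4** yields integers which work modulo $p^{s+1}$. Hence such integers exist for every $s$.

Join $\alpha$ and $\beta$ when $\varepsilon_\alpha H\varepsilon_\beta\ne0$, and choose a spanning tree of the resulting connected graph. Define $n_\alpha$ so that, for each edge of the tree, $n_\alpha-n_\beta$ is a degree occurring in $\varepsilon_\alpha H\varepsilon_\beta$. These integers work modulo every $p^s$, and the assertion follows. ■

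**2.6.Lemma** (Rickard, Neeman, Benson–Carlson–Rickard)**.**

(i) *Two algebras are derived equivalent if and only if one is the endomorphism algebra of a tilting complex over the other. Derived equivalence is preserved by tensor products and by flat extension of scalars. Derived equivalent symmetric algebras are stably equivalent of Morita type.*

(ii) *Let $T$ be a bounded complex of projective $\Lambda$-modules. Suppose that every complex $Y$ of arbitrary modules with $\mathrm{Hom}^\bullet(T,Y)$ acyclic is itself acyclic. Then $\mathrm{thick}(T)=K^b(\mathrm{proj}\,\Lambda)$.*

(iii) *A bounded complex of projective $\hat\Lambda$-modules whose reduction is tilting is itself tilting. Its endomorphism algebra is a $W$-free lift of that of the reduction.*

(iv) *Let $\Delta$ be a subgroup of order $p$ of a finite group $\Gamma$. If the support variety of a $k\Gamma$-module $Y$ lies in that of $k_\Delta{\uparrow}^\Gamma$, then $Y\in\mathrm{thick}(k_\Delta{\uparrow}^\Gamma)$ in the stable category.*

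**Proof.** For (i) see [Ri1], [Ri2] and [Rq, §2.2.1]; for (ii) see [Ne]; for (iii) see [Ri3]. The subcategory in (iv) is a tensor ideal, because every $k\Delta$-module is filtered by trivial modules. By [BCR, Theorem 3.4], membership of a thick tensor ideal is decided by support varieties. ■

**2.7.Lemma.** *Let $A_1$ and $A_2$ be indecomposable $\mathcal O$-algebras. If $A_1\otimes\mathcal OC_p$ and $A_2\otimes\mathcal OC_p$ are derived equivalent, then so are $A_1$ and $A_2$.*

**Proof.** Identify the centres of the two tensor products through the equivalence, and let $u_i$ generate the $i$-th copy of $C_p$. Map $Z(A_i)$ onto $k$, and map $u_i$ to $1+\eta\in k[\eta]/(\eta^2)$. An element $y\in\langle u_1,u_2\rangle$ then maps to $1+\ell_i(y)\eta$, where $\ell_i$ is a homomorphism to $(k,+)$ with $\ell_i(u_i)=1$.

For at least one $y\in\{u_1,u_2,u_1u_2\}$, both $\ell_1(y)$ and $\ell_2(y)$ are non-zero. By Nakayama's lemma, $A_i\otimes\mathcal O\langle u_i\rangle=A_i\otimes\mathcal O\langle y\rangle$ for both $i$.

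Let $T$ be the tilting complex over $A_1\otimes\mathcal O\langle y\rangle$. Its endomorphism complex is a bounded complex of free $\mathcal O\langle y\rangle$-modules whose only cohomology, $A_2\otimes\mathcal O\langle y\rangle$, is free. Hence $T/(y-1)T$ is a tilting complex over $A_1$ with endomorphism algebra $A_2$. ■

## 3. Lifting and $p$-local structure for $A$

**3.1.Notation and assumption.** Let $R=kGb$ and $A$ be as in **1.3**, and let $N$ induce the stable equivalence. Set $\hat R=WGb$.

**3.2.Lemma.** *After replacing $A$ by the Morita equivalent algebra $\mathrm{End}_A(N)$, the following hold.*

(i) *$R$ is a unital subalgebra of $A$, and $A=R\oplus Q$ for a projective $(R,R)$-bimodule $Q$.*

(ii) *The kernel of the multiplication $A\otimes_RA\to A$ is a projective $(A,A)$-bimodule.*

(iii) *The restriction $HH^n(A)\to HH^n(R,A)$ is bijective for $n\ge1$.*

**Proof.** The $A$-module $N$ is a progenerator, since $A$ is a summand of $N^\vee\otimes_RN$. After the replacement, the functors given by $N$ and $N^\vee$ are induction and restriction along $R\to A$.

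These adjoint functors induce equivalences between the stable categories of bimodules that are projective on the left. So the unit $R\to A$ and the counit $A\otimes_RA\to A$ are stable isomorphisms. Since the bimodule $R$ is indecomposable and not projective, this gives (i) and (ii).

Finally, $HH^n(R,A)=\mathrm{Ext}^n_{A^e}(A\otimes_RA,A)$, and restriction is induced by the counit. So (ii) implies (iii). ■

**3.3.Lemma.** *Let $\mathcal O$ have characteristic zero. There is an $\mathcal O$-algebra $A_{\mathcal O}$ with a homomorphism $\mathcal OGb\to A_{\mathcal O}$ which reduces to $R\to A$. This pair is unique up to isomorphism.*

**Proof.** Let $\varpi$ be a uniformiser. On a free $\mathcal O$-module lifting $A$, choose a bilinear lift $\mu$ of the multiplication and a linear lift $\varphi$ of $R\to A$. Suppose that $\mu$ is associative and $\varphi$ is multiplicative modulo $\varpi^n$. The two errors, divided by $\varpi^n$, reduce to a Hochschild cocycle $a\in C^3(A,A)$ and a cochain $f\in C^2(R,A)$ with $a|_R=\pm\delta f$.

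By **3.2**(iii) in degree three, $a$ is a coboundary. Changing $\mu$ by a multiple of $\varpi^n$, we get $a=0$. Now $f$ is a cocycle. By **3.2**(iii) in degree two, it is the restriction of a cocycle on $A$ plus a coboundary. Changing $\mu$ and $\varphi$ accordingly, we get $f=0$. The limit gives existence. The idempotent $\varphi(1)$ lifts $1$, so it is the identity element.

Suppose that two solutions agree modulo $\varpi^n$. Their differences give a cocycle $g\in C^2(A,A)$ and a cochain $\psi\in C^1(R,A)$ with $g|_R=\pm\delta\psi$. Injectivity in degree two lets us remove $g$ by a linear automorphism congruent to $1$ modulo $\varpi^n$. Surjectivity in degree one then lets us remove $\psi$ in the same way. The limit gives uniqueness. ■

**3.4.Lemma.** *Set $\hat A=A_W$.*

(i) *$\hat A=\hat R\oplus\hat Q$ for a projective $(\hat R,\hat R)$-bimodule $\hat Q$.*

(ii) *The multiplication $\hat A\otimes_{\hat R}\hat A\to\hat A$ splits as a bimodule map. In particular, $K\otimes\hat A$ is semisimple.*

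(iii) *If $X$ is an $(\hat A,\hat A)$-bimodule, then $X^G=X^{\hat A}+\mathrm{Tr}_1^G(X)$. Here $G$ acts by conjugation, and $X^{\hat A}$ is the centraliser of $\hat A$ in $X$.*

**Proof.** A lattice with projective reduction is projective. This proves (i), and shows that the kernel $Q'$ of the multiplication is projective. Since $A^e$ is self-injective, $\mathrm{Ext}^1(\hat A,Q')/p$ embeds in $\mathrm{Ext}^1(A,Q'/pQ')=0$. So the multiplication splits. Every $K\otimes\hat A$-module is then a summand of a module induced from $KGb$, and is therefore projective.

Let $\sum x_i\otimes y_i$ be the image of $1$ under a splitting. The element $1\otimes1-\sum x_i\otimes y_i$ of $Q'$ is $G$-fixed, so it lies in $\mathrm{Tr}_1^G(Q')$. For $f\in X^G$, apply the map $x\otimes y\mapsto xfy$. We find that $f-\sum x_ify_i\in\mathrm{Tr}_1^G(X)$, and $\sum x_ify_i\in X^{\hat A}$. ■

**3.5.Notation.** We take $Q=\hat Q/p\hat Q$. Let $(P,e_P)$ be a maximal $b$-Brauer pair, and let $u$ be an element of order $p$ in the centre of its fusion system. Let $(\langle u\rangle,e)\le(P,e_P)$, and set
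$$C=C_G(u),\qquad B=kCe,\qquad M=eA,\qquad\mathcal E=\mathrm{End}_A(M)=eAe.$$
We also write $e$ for its lift to $Z(WC)$.

Let $\pi:\mathcal E\to B$ be the projection onto $eRe$ followed by truncation to $kC$. The homomorphism $B\to\mathcal E$, $\beta\mapsto\beta b$, is a section of $\pi$, and we use it to regard $B$ as a subalgebra of $\mathcal E$. Then $\pi$ is a $(B,B)$-bimodule retraction. For a central element $z$ of $A$ or $\hat A$, we write $\pi(z)$ for the image of $ze$.

**3.6.Lemma.** *The map $\theta:Z(B)\to Z(B)$, $\theta(y)=\mathrm{Br}_{\langle u\rangle}(\mathrm{Tr}_C^G(y))e$, is bijective, and $\theta(ue)$ is a unit.*

**Proof.** Suppose that a Brauer pair contains both $(\langle u\rangle,e)$ and $(\langle u^g\rangle,e^g)$. Then $u^g=u$. Indeed, if $h$ conjugates this pair into $(P,e_P)$, then $u^h=u=u^{gh}$ by the choice of $u$.

Let $I_n$ be the ideal of $Z(B)$ spanned by the elements $y=\mathrm{Tr}_S^C(a)$, where $S\le C$ is a $p$-subgroup of order at most $p^n$ and $a\in B^S$. Since $u$ acts trivially on $B$, we may assume that $u\in S$. We have $I_0=0$, and $I_n=Z(B)$ for large $n$. Mackey's formula gives
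$$\theta(y)=\sum_g\mathrm{Tr}_{C\cap S^g}^C\big(\mathrm{Br}_{\langle u\rangle}(a^g)e\big),$$
where $g$ runs over representatives of those double cosets $SgC$ with $u\in S^g$. The double coset $C$ contributes $y$.

Let $g\notin C$. If $S^g\not\le C$, the corresponding term lies in $I_{n-1}$. If $S^g\le C$, the first paragraph shows that $\mathrm{Br}_{S^g}(e^g)\mathrm{Br}_{S^g}(e)=0$. Then $\mathrm{Br}_{\langle u\rangle}(a^g)e$ is a sum of traces from proper subgroups of $S^g$, and again the term lies in $I_{n-1}$.

Thus $(\theta-1)I_n\subseteq I_{n-1}$, and $\theta$ is bijective. Take $n$ minimal with $I_n=Z(B)$. Then $\theta(ue)$ is congruent to $ue$ modulo a proper ideal of the local ring $Z(B)$, so it is a unit. ■

**3.7.Lemma.**

(i) *$\ker\pi$ is a free $k\langle u\rangle$-module under conjugation.*

(ii) *$\pi$ maps $Z(\hat A)$ onto $Z(B)$.*

(iii) *$\chi(ue)\ne0$ for every absolutely irreducible character $\chi$ of $K\otimes\hat A$.*

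**Proof.** (i) The $k\langle u\rangle$-module $\mathcal E=eRe\oplus eQe$ is a permutation module with Brauer quotient $B$, and $\pi$ is the Brauer homomorphism on its fixed points. So the summand $\ker\pi$ has zero Brauer quotient and is free.

(ii) Let $y\in Z(WCe)$. By **3.4**(iii), there is $z\in Z(\hat A)$ with
$$z\equiv\mathrm{Tr}_C^G(y)b\pmod{\mathrm{Tr}_1^G(\hat A)}.\tag{1}$$
Then $\pi(z)$ is the image under $\theta$ of the reduction of $y$. Now use **3.6**.

(iii) Let $L$ be a lattice affording $\chi$ over the valuation ring $W'$ of a finite extension of $K$. Let $\omega_\chi$ be its central character. We first show that $\chi(1)\notin|G|W'$.

By **3.4**(iii), every $G$-endomorphism of $L$ is a scalar plus an element of $\mathrm{Tr}_1^G(\mathrm{End}_{W'}L)$. So if $\chi(1)\in|G|W'$, every such endomorphism has trace in $|G|W'$. Under the trace form, the dual of the lattice $\mathrm{End}_{W'G}(L)$ is $|G|^{-1}\mathrm{Tr}_1^G(\mathrm{End}_{W'}L)$. Hence the identity of $L$ is a trace, and $L$ is $W'G$-projective. By **3.4**(ii), $L$ is projective over $W'\otimes\hat A$. Its reduction is then a projective $A$-module with endomorphism ring $k$. This is impossible, since $A$ is symmetric, indecomposable and not simple.

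Take $y=ue$ in (1). By **3.6**, $z$ is a unit of the local ring $Z(\hat A)$. Therefore
$$|G:C|\,\chi(ue)\equiv\omega_\chi(z)\chi(1)\not\equiv0\pmod{|G|W'}.\qquad■$$

## 4. Construction of a factorisation

The construction of this section will be used twice, so we give it in a general setting.

**4.1.Notation and assumption.** In this section, $\Lambda$ is a $k$-algebra, $M$ is a $\Lambda$-module and $\mathcal E=\mathrm{End}_\Lambda(M)$. Let $x\in\mathcal E$ satisfy $x^p=c$ with $c\in Z(\Lambda)$, and set $D=\mathrm{ad}(x)$. Then $D^p=0$ and
$$D^{p-1}a=\sum_{i=0}^{p-1}x^iax^{p-1-i}.$$
We assume the following.

- (a) $B$ is an indecomposable unital subalgebra of $\ker D$, and $B$ is symmetric or commutative.
- (b) $\pi:\mathcal E\to B$ is a $(B,B)$-bimodule retraction with $\pi D=0$ and $\pi(x)=0$.
- (c) $\ker\pi$ is free over $k[D]/(D^p)$.

Set $H=\ker D/\operatorname{im}D^{p-1}$. By (c) we have $\ker D=B\oplus\operatorname{im}D^{p-1}$. Hence $x\in\operatorname{im}D^{p-1}$, and $\pi$ induces an algebra isomorphism $H\cong B$. Moreover, inclusion induces an isomorphism $H\cong\ker D^{p-1}/\operatorname{im}D$.

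For a factorisation $T$ of $c$, let $\Psi(T)$ be the $\mathbb Z/p$-graded $\Lambda[x]$-module with $T^0$ in degree $0$ and a copy of $T^1$ in each of the degrees $1,\dots,p-1$. The action of $x$ is given by
$$T^0\xrightarrow{d}T^1\xrightarrow{1}\cdots\xrightarrow{1}T^1\xrightarrow{d}T^0.$$
An even cycle $f$ of $\mathrm{End}(T)$ gives an endomorphism $\Psi(f)$ of $\Psi(T)$.

**4.2.Lemma.** *We have $M\cong\Psi(T)$ as $\Lambda[x]$-modules, for some factorisation $T$ of $c$.*

**Proof.** Since $x\in\operatorname{im}D$, there is $h\in\mathcal E$ with $[h,x]=x$. Then $x$ maps the generalised $\lambda$-eigenspace of $h$ into the generalised $(\lambda+1)$-eigenspace. Choosing representatives of $k/\mathbb F_p$, we obtain a $\mathbb Z/p$-grading of $M$ in which $x$ has degree one.

It suffices to treat an indecomposable graded summand $Y=\bigoplus Y_i$. On $Y$ we have $x=D^{p-1}y$ for some $y$ of degree $2$. Set
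$$g_i=x^iyx^{p-2-i}\quad(0\le i\le p-2),\qquad f=1-\sum_ig_i.$$
These endomorphisms have degree zero and satisfy
$$xg_i=g_{i+1}x\quad(i\le p-3),\qquad xg_{p-2}=fx,\qquad xf=g_0x.$$

For $r\in\mathbb Z/p$, let $\sigma_r$ act as $g_i$ on $Y_{r+i}$ for $0\le i\le p-2$, and as $f$ on $Y_{r-1}$. The relations above say that $\sigma_r$ commutes with $x$. Also $\sum_r\sigma_r=1$. The ring of graded endomorphisms of $Y$ is local, so some $\sigma_r$ is invertible.

For $0\le i\le p-3$, the map $x:Y_{r+i}\to Y_{r+i+1}$ is a right factor of $g_i|_{Y_{r+i}}$ and a left factor of $g_{i+1}|_{Y_{r+i+1}}$. It is therefore bijective. After the grading is shifted so that $r=1$, the module $Y$ has the required form. ■

**4.3.Lemma.** *Suppose that $M=\Psi(T)$, and give $\mathcal E$ and $H$ the resulting $\mathbb Z/p$-gradings.*

(i) *$\Psi$ induces an algebra isomorphism $E^{\rm ev}(T)\cong H_0$.*

(ii) *$E^{\rm odd}(T)$ embeds in $H_1$.*

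(iii) *$H_j=0$ for $1\le j\le p-2$.*

**Proof.** (i) The elements of $(\ker D)_0$ are exactly the maps $\Psi(f)$. Let $s\in\mathcal E_1$ have components $s_i:M_i\to M_{i+1}$. Expanding the formula for $D^{p-1}$ gives
$$D^{p-1}s=\Psi([d,h]),\quad\text{where}\quad h|_{T^0}=s_0,\quad h|_{T^1}=s_{p-1}+d(s_1+\dots+s_{p-2}).\tag{2}$$
Every odd $h$ arises in this way, which proves (i).

(ii) To an odd cycle $g$ attach $s=(g|_{T^0},0,\dots,0,g|_{T^1})$. By (2), $s\in\ker D^{p-1}$. If $s=Df$ with $f\in\mathcal E_0$, then $f_1=\dots=f_{p-1}$, so $g$ is a boundary. The converse is clear. Hence $E^{\rm odd}(T)$ embeds in $(\ker D^{p-1}/\operatorname{im}D)_1\cong H_1$.

(iii) Let $f\in(\ker D)_j$. The maps $x:M_j\to M_{j+1}$ and $x^{p-2}:M_1\to M_{p-1}$ are bijective. So there is $s:M_{p-1}\to M_j$ with $xsx^{p-2}=f$ on $M_1$. Extend $s$ by zero. Then $f-D^{p-1}s$ commutes with $x$ and vanishes on $M_1$, hence on $M_2,\dots,M_{p-1}$. It also vanishes on $M_0$, because $x$ is injective on $M_j$. ■

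**4.4.Lemma.** *The factorisation in **4.2** can be chosen so that $E^{\rm odd}(T)=0$ and $f\mapsto\pi(\Psi(f))$ induces an isomorphism $E(T)\cong B$.*

**Proof.** Let $h\in\mathcal E$ act on $M_i$ as the scalar $i$. Then $\mathrm{ad}(h)$ induces the Euler derivation of $H$. For $\beta\in B$ we have $\pi([h,\beta])=[\pi(h),\beta]$, so this derivation is inner.

Decompose $T$ into indecomposable factorisations, and let $\varepsilon_\alpha$ be the non-zero images in $H_0$ of the projections. By **2.4**, the space $\varepsilon_\alpha H\varepsilon_\beta$ lies in degree $n_\alpha-n_\beta$.

Suppose that $p$ is odd and that $\varepsilon_\alpha H\varepsilon_\beta\neq0$. Then $\varepsilon_\beta H\varepsilon_\alpha\ne0$ by **4.1**(a). By **4.3**(iii), both $n_\alpha-n_\beta$ and its negative lie in $\{0,-1\}$ modulo $p$. So they are zero, and $H=H_0$.

If $p=2$, we obtain $H=H_0$ by shifting the parity of the summands with $n_\alpha$ odd. In both cases the assertion follows from **4.3**. ■

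## 5. A central unit of order $p$

**5.1.Notation.** We return to the notation of **3.5**. By **3.7**(ii), there is a unit $t\in Z(\hat A)$ with $\pi(t)=ue$. We write $u$ and $t$ also for the endomorphisms that they induce on $e\hat A$ and on $M$. By **3.7**(i), assumption **4.1** holds with
$$\Lambda=A,\qquad x=u-t,\qquad c=1-t^p.$$
Note that $D=\mathrm{ad}(u)$. Let $T$ be as in **4.4**. Lift it to a graded projective $\hat A$-module $\hat T$ with an odd endomorphism $d$.

Set $\Sigma(w)=\sum_{i=0}^{p-1}w^it^{p-1-i}$, where $w$ is a variable, and put
$$\hat\Psi(\hat T)=\hat T^0\oplus\bigoplus_{i=0}^{p-2}w^i\hat T^1.$$
Let $U$ be multiplication by $w$ on this module, subject to the rules
$$(w-t)m=dm\quad(m\in\hat T^0),\qquad\Sigma(w)m=dm\quad(m\in\hat T^1).$$
An even endomorphism $f$ commuting with $d$ induces a map $\hat\Psi(f)$ commuting with $U$. Since $(w-t)\Sigma(w)=w^p-t^p$, we have
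$$U^p=t^p+\hat\Psi(d^2).\tag{3}$$
Since $\Sigma(w)\equiv(w-t)^{p-1}\pmod p$, we can identify the projective module $\hat\Psi(\hat T)$ with $e\hat A$ in such a way that $U\equiv u\pmod p$.

**5.2.Lemma.** *Without changing $t$ and $d$ modulo $p$, we can arrange that $d^2=1-t^p$. Then $U^p=1$.*

**Proof.** Write $d^2=1-t^p+p\omega$ and $u=U+pa$. Taking $p$-th powers modulo $p^2$ and using (3), we get $\Psi(\omega)=-D^{p-1}a$ in $\mathcal E$. By **4.3**(i), $\omega$ is a boundary modulo $p$. So we can adjust $d$ to obtain $d^2\equiv1-t^p\pmod{p^2}$. By **2.3**(i), we can then arrange that
$$d^2=1-t^p+p^2z,\qquad z\in Z(\hat A).$$

By Hensel's lemma, every element of $1+p^2Z(\hat A)$ is the $p$-th power of an element of $1+pZ(\hat A)$. For $p=2$ this uses $(1+2a)^2=1+4(a+a^2)$ and the fact that $k$ is algebraically closed. So there is a central $t'\equiv t\pmod p$ with $t'^p=t^p-p^2z$. Replace $t$ by $t'$, and form $U$ from the new $t$ and $d$. ■

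**5.3.Lemma.** *There is an even idempotent $\varepsilon\in\mathrm{End}(\hat T)$ commuting with $d$ such that $(1-2\hat\Psi(\varepsilon))U$ is conjugate to $u$ in $(e\hat Ae)^\times$. For odd $p$ we can take $\varepsilon=0$.*

**Proof.** Let $\gamma$ be conjugation by $u$, and set $\mathrm{Tr}=\sum_{i=0}^{p-1}\gamma^i$. Consider any $V=(1+pa)u$ in $e\hat Ae$ with $V^p=1$. Then $\mathrm{Tr}(a)\equiv0\pmod p$, so by **3.7**(i) the reduction $\bar a$ lies in $B\oplus(\gamma-1)\mathcal E$.

Conjugating $V$ by $1+pa'$ adds $(1-\gamma)a'$ to $a$ modulo $p$. We may therefore assume that $a=\beta+pa''$, where $\beta$ commutes with $u$ and lifts $\pi(\bar a)$. Then
$$1=V^p\equiv(1+p\beta)^p+p^2\,\mathrm{Tr}(a'')\pmod{p^3}.$$
Subtract $1$, divide by $p^2$ and apply $\pi$. We find that $\pi(\bar a)=0$ if $p$ is odd, and that $\pi(\bar a)$ is an idempotent if $p=2$.

If $\pi(\bar a)=0$, we now have $V\equiv u\pmod{p^2}$. Then $g=p^{-1}\sum_{i=0}^{p-1}V^iu^{-i}$ is a unit of $e\hat Ae$, and $Vg=gu$.

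Apply this to $V=U$. This settles the case of odd $p$. For $p=2$, the even cycles of $\mathrm{End}(\hat T)$ map onto $E(T)\cong B$ by **2.3**(iii). So the idempotent $\pi(\bar a)$ lifts to an idempotent cycle $\varepsilon$. The element $V=(1-2\hat\Psi(\varepsilon))U$ has square $1$, and its invariant $\pi(\bar a)$ is zero. ■

**5.4.Lemma.** *We have $t^p=1$ in $Z(\hat A)$.*

**Proof.** Let $L$ be an absolutely simple module in characteristic zero, with character $\chi$. The trace of $u$ on $\mathrm{Hom}_{\hat A}(e\hat A,L)$ is $\chi(ue)$.

Let $T'$ be $\varepsilon\hat T$ or $(1-\varepsilon)\hat T$. The matrix of $U$ on $\hat\Psi(T')$ has two diagonal blocks. One is $t$, and the other is the companion matrix of $\Sigma$, whose trace is $-t$. Hence the trace of $U$ on $\mathrm{Hom}(\hat\Psi(T'),L)$ is
$$\omega_\chi(t)\big(\dim\mathrm{Hom}(T'^0,L)-\dim\mathrm{Hom}(T'^1,L)\big).$$

Suppose that $\omega_\chi(1-t^p)\ne0$. Then $d$ is invertible on $\mathrm{Hom}(T',L)$, so this trace is zero for both choices of $T'$. By **5.3** we get $\chi(ue)=0$, contrary to **3.7**(iii).

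Thus $1-t^p$ annihilates every simple module of the semisimple algebra $K\otimes\hat A$, and so it is zero. ■

## 6. The tilting complex

**6.1.Notation.** By **5.4**, $T$ is a factorisation of $0$. By **2.2**, we may regard it as a bounded complex of projective $A$-modules.

Let $w$ now generate a group of order $p$, and set
$$\tilde A=A\otimes k\langle w\rangle=A[X]/(X^p),\qquad X=w-t.$$
Let $A_u$ be the $\tilde A$-module $A$ on which $w$ acts as left multiplication by $u$. Thus $M=eA$ is a summand of $A_u$, and $X$ acts on it as $x$. Let $A_t$ be the module $A$ on which $w$ acts as $t$, so that $X$ acts as zero.

**6.2.Lemma.** *If $T$ is any bounded complex of projective $A$-modules with $\Psi(T)\cong M$, then $\mathrm{thick}(T)=K^b(\mathrm{proj}\,A)$.*

**Proof.** Grade $M$ by placing $T^{2j}$ in degree $pj$ and the copies of $T^{2j+1}$ in degrees $pj+1,\dots,pj+p-1$. Then $X$ has degree one. Filtering by degree shows that $M\in\mathrm{thick}(A_t)$ in the stable category of $\tilde A$. We first prove that, conversely, $A_t\in\mathrm{thick}(M)$.

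*Step 1: the variety of $A_t$.* Set $\Gamma=G\times\langle w\rangle$ and $\Delta=\langle(u^{-1},w)\rangle$. The module $k_\Delta{\uparrow}^\Gamma$ is $kG$, with $w$ acting as left multiplication by $u$. Its support variety $\mathcal V$ is an irreducible curve. Its non-projective summand $eR$ is also a summand of $M{\downarrow}_\Gamma$. Hence the variety of $A_t{\downarrow}_\Gamma$ contains $\mathcal V$.

By **3.2**(iii), the algebra map $H^*(G,k)\to HH^*(R,A)$ lifts to $HH^*(A)$. So the action of $H^*(\Gamma,k)$ on $A_t{\downarrow}_\Gamma$ factors through
$$H^*(\Gamma,k)\to HH^*(\tilde A)\to\mathrm{Ext}^*_{\tilde A}(A_t,A_t)=A\otimes\mathrm{Ext}^*_{k[X]/(X^p)}(k,k).$$
The image commutes with $A$, so it lies in $Z(A)\otimes\mathrm{Ext}^*(k,k)$. Modulo nilpotent elements, this is a polynomial ring in one variable. Thus the variety of $A_t{\downarrow}_\Gamma$ lies in an irreducible variety of dimension at most one. It therefore equals $\mathcal V$.

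*Step 2: $A_t\in\mathrm{thick}(M)$.* By **2.6**(iv), $A_t{\downarrow}_\Gamma\in\mathrm{thick}(k_\Delta{\uparrow}^\Gamma)$. Apply the exact functor $-\otimes_{kG}A$. By **3.4**(ii), $A_t$ is a summand of $A_t\otimes_{kG}A$. So $A_t\in\mathrm{thick}(A_u)$.

For $\tilde A$-modules that are projective over $A$, the stable morphisms in all degrees are given by the Tate cohomology of $\langle w\rangle$ with coefficients in $\mathrm{Hom}_A$. The permutation $k\langle u\rangle$-modules $eA(1-e)$ and $(1-e)Ae$ have zero Brauer quotient, so they are free. Hence the summands $M$ and $(1-e)A$ of $A_u$ generate mutually orthogonal thick subcategories.

Accordingly $A_t$ splits into two parts. The two projections are central idempotents of its stable endomorphism algebra, which is the indecomposable algebra $A$. So one part is zero. Since $M$ is non-projective and lies in $\mathrm{thick}(A_t)$, the non-zero part is the one in $\mathrm{thick}(M)$.

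*Step 3: generation.* For an $A$-projective $\tilde A$-module $L$, let $\Pi(L)$ be the unbounded complex
$$\cdots\to L\xrightarrow{X}L\xrightarrow{X^{p-1}}L\xrightarrow{X}\cdots.$$
Let $Y$ be a complex of arbitrary $A$-modules such that $\mathrm{Hom}^\bullet(T,Y)$ is acyclic. The functor $\Pi$ sends projective modules to contractible complexes, and short exact sequences to degreewise split ones. So the modules $L$ for which $\mathrm{Hom}^\bullet(\Pi(L),Y)$ is acyclic form a thick subcategory of the stable category.

This subcategory contains $M$. Indeed, $\Pi(M)$ is the direct sum, over $j\in\mathbb Z$, of the complexes
$$\cdots\to M_j\to M_{j+1}\to M_{j+p}\to\cdots.$$
These are shifts of $T$ when $j\equiv0$ or $-1\pmod p$, and are contractible otherwise.

By Step 2, the subcategory contains $A_t$. Since $\Pi(A_t)=\bigoplus_iA[i]$, the complex $Y$ is acyclic. Now apply **2.6**(ii). ■

**6.3.Lemma.** *There is a tilting complex over $A$ with endomorphism algebra $B$.*

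**Proof.** By **4.4**, the graded algebra $E(T)$ has no odd part and is isomorphic to $B$. By **3.7**(ii), its centre is the image of $Z(\hat A)$. So by **2.3**(ii) and (iii), $T$ lifts to a complex $\hat T$ of projective $\hat A$-modules, and $E(\hat T)$ is a graded $W$-algebra lifting $E(T)$.

The centre of $E(\hat T)$ maps onto that of $E(T)$. The algebra $K\otimes E(\hat T)$ is the endomorphism algebra of the total cohomology of $K\otimes\hat T$, so it is semisimple by **3.4**(ii). Thus **2.5** applies.

Write $T\simeq\bigoplus T_\alpha$ with indecomposable summands. By **2.5**, there are integers $n_\alpha$ such that $\mathrm{Hom}(T_\beta,T_\alpha[i])=0$ unless $i=n_\alpha-n_\beta$. The complex $\bigoplus T_\alpha[n_\alpha]$ therefore has no self-extensions in non-zero degrees, and its endomorphism algebra is $E(T)\cong B$. It generates $K^b(\mathrm{proj}\,A)$ by **6.2**. ■

**6.4.Lemma.** *If $G=G_1\times\langle u\rangle$, then $\hat A$ and $\hat R$ are derived equivalent over $W$.*

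**Proof.** Here $e=b$, $M=A$ and $B=R=R_1\otimes k\langle u\rangle$, where $R_1$ is a block of $kG_1$.

We apply §4 a second time, now to $A$ as an $(R_1,A)$-bimodule, with the same $x=u-t$. The endomorphism algebra is
$$A^{G_1}=Z(R)\oplus Q^{G_1}.$$
As $Q$ is a projective bimodule, $Q^{G_1}$ is free over $k[\langle u\rangle\times\langle u\rangle]$, and hence free under conjugation by $u$. So **4.1** holds with the commutative algebra $Z(R)$ in place of $B$, and with $c=0$.

By **4.4** and **2.2**, we have $A\cong\Psi(T)$ for a bounded complex $T$ of summands of this bimodule. Moreover, $E(T)\cong Z(R)$ is the image of $Z(\hat A)$.

The reduction map $\hat A^{G_1}\to A^{G_1}$ is onto, because $Z(\hat R)$ maps onto $Z(R)$ and $Q^{G_1}=\mathrm{Tr}_1^{G_1}(Q)$. So the terms of $T$, and the maps between them, lift. By **2.3**(ii), $T$ lifts to a complex $\hat T$ of $(\hat R_1,\hat A)$-bimodules.

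Now regard $T$ as a complex of projective $A$-modules. The elements of $R_1$ and the element $t$ act on it as chain maps of degree zero. Under $\pi\Psi$ they map to $R_1$ and $u$, which generate $R$. By **4.3**, the complex $T$ therefore has no self-extensions in non-zero degrees, and
$$R_1\otimes k\langle u\rangle\to\mathrm{End}_{K^b(A)}(T),\qquad u\mapsto t,$$
is an isomorphism.

By **6.2**, $T$ is tilting, and by **2.6**(iii) so is $\hat T$. Since $t^p=1$ holds in $\hat A$, the displayed map lifts to a homomorphism $\hat R\to\mathrm{End}_{K^b(\hat A)}(\hat T)$. This is an isomorphism by Nakayama's lemma. ■

## 7. Proof of main results

**7.1.Proof of 1.3.** By **6.3** and **2.6**(i), $A$ is derived equivalent to $B$. The algebra $B$ depends only on $R$ and $u$, so the same conclusion holds with $R$ in place of $A$. ■

**7.2.Proof of 1.4.** The "only if" part follows from **2.6**(i).

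Conversely, suppose that $A\otimes\mathcal OC_p$ is stably equivalent of Morita type to the block $R\otimes\mathcal OC_p$ of $G\times C_p$. The factor $C_p$ is central in the fusion system of this block. If $\mathcal O=k$, the two algebras are derived equivalent by **1.3**.

Let $\mathcal O$ have characteristic zero. Replace $A\otimes\mathcal OC_p$ by the Morita equivalent endomorphism algebra of the bimodule. This algebra receives a homomorphism from $R\otimes\mathcal OC_p$, and its reduction is as in **3.2**. By the uniqueness in **3.3**, it is the scalar extension to $\mathcal O$ of the corresponding lift over $W$. By **6.4** and **2.6**(i), the two algebras are again derived equivalent.

In both cases, **2.7** shows that $A$ and $R$ are derived equivalent. ■

**7.3.Proof of 1.5.** The centre and the number of simple modules are derived invariants, so (i) follows from **1.3**.

If $R'$ is the Brauer correspondent of a block $R$ with defect group $P$, then $R\otimes\mathcal OC_p$ has defect group $P\times C_p$ and Brauer correspondent $R'\otimes\mathcal OC_p$. So (ii) follows from **1.4**. Finally, (iii) follows from (ii) and **2.6**(i). ■
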